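# The modular characters of the symmetric groups are PSPACE-complete, and James's conjecture fails for every $e$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each fixed prime $p$, we prove that computing the irreducible formal characters of the symmetric groups in characteristic $p$ is PSPACE-complete. Hence their decomposition numbers have no counting formula, even with signs, unless PSPACE = PP. We also prove that James's conjecture fails for every $e\ge2$ in every sufficiently large characteristic. Both results come from a construction that realises explicit Gorenstein algebras as weight spaces of simple modules.

## 1. Introduction

Let $H_r=H_r(\mathbb F,q)$ be the Hecke algebra of $S_r$. Assume that $1+q+\dots+q^{e-1}=0$, with $e\ge2$ minimal. The group algebra $\mathbb F_pS_r$ is the case $q=1$, $e=p$. Write $S^\lambda$ for the Specht modules and $D^\lambda$, with $\lambda$ $e$-regular, for the simple modules.

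For $\mathbf i\in(\mathbb Z/e)^r$, let $1_{\mathbf i}$ be the projection onto the corresponding generalised eigenspace of the Jucys–Murphy elements. The numbers $\dim 1_{\mathbf i}D^\lambda$ make up the *formal character* of $D^\lambda$. They determine the decomposition matrix $[S^\lambda:D^\mu]$, and are determined by it.

**Previous results.** Over $\mathbb C$ the decomposition numbers are values of Kazhdan–Lusztig polynomials [A]. James [J] conjectured that the same numbers are correct in characteristic $\ell$ when $r<e\ell$. Geck [G] and Brunat–Neunhöffer [BN] reformulated the case $\ell>r$ using the asymptotic $q$-Schur algebra.

Williamson [W] disproved the conjecture for $e=\ell$. With Kontorovich and McNamara he showed that the underlying torsion grows exponentially. Speyer [S] found a counterexample with $(e,\ell,r)=(4,7,24)$, reports further ones due to Mathas, and leaves $e=2,3$ open.

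In general, decomposition numbers are values of $p$-Kazhdan–Lusztig polynomials [RW, EL], whose computation requires ranks of large matrices. The underlying question has remained open: is there a formula comparable to the one in characteristic zero? Hardness results are known for ordinary characters of $S_r$ [IPP], but those characters do have a signed counting formula.

**New results.** Partitions are written in unary.

**Theorem A.** *Fix a prime $p$. For $\mathbb F_pS_r$, the function $(\lambda,\mathbf i)\mapsto\dim1_{\mathbf i}D^\lambda$ is computable in polynomial space. Every language in PSPACE can be decided in polynomial time from two of its values. The second assertion also holds for $H_r(\mathbb F,q)$, for any fixed $(\mathbb F,q)$ with $\operatorname{char}\mathbb F>0$ and $e\ge3$.*

The class GapP consists of differences of two #P functions. It is the standard formalisation of a signed counting formula.

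**Theorem B.** *Fix a prime $p$. If the decomposition numbers of the symmetric groups in characteristic $p$ lie in GapP, then PSPACE = PP. If they are computable in polynomial time with an oracle in the counting hierarchy, then that hierarchy collapses and equals PSPACE. The same holds for the weight multiplicities of the simple polynomial $GL_r(\overline{\mathbb F}_p)$-modules of degree $r$.*

Coefficients of Kazhdan–Lusztig polynomials, with elements given by reduced words, lie in GapP: expand the defining recursion as a sum over Bruhat chains. So, unless PSPACE = PP, Theorem B excludes every uniform formula built from them by exponentially long sums and polynomially long products.

**Theorem C.** *There are absolute constants $C,\ell_0$ with the following property. For every $e\ge2$ and every prime $\ell\ge\ell_0$ there is*
$$r\le Ce(\log\ell)^{14}$$
*such that, for every $(\mathbb F,q)$ of characteristic $\ell$ with this value of $e$, the decomposition matrix of $H_r(\mathbb F,q)$ differs from the one over $\mathbb C$.*

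Thus James's conjecture fails for all $e$ once $\ell$ exceeds an absolute constant. For fixed $e$, including $2$ and $3$, the exceptional primes outgrow every polynomial in $r$. In particular, the version for $q$-Schur algebras with $\ell>r$ studied in [G, BN] fails for every $e$. When $e=\ell$, [W] gives a smaller exponent for infinitely many $\ell$.

We do not prove hardness for $e=2$ in odd characteristic, or for the single number $\dim D^\lambda$.

**Sources of ideas.** Realising intersection numbers as Gram matrices is Williamson's idea [W]. Our use of spectral parameters follows [KKK]. The truncated character in §3 is Feigin's homomorphism, and the modules of Lemma 4 were suggested by cluster variables. Encoding computations in binomial ideals goes back at least to [MM].

## 2. Forms and diagrams

A *form* is a linear functional $\int$ on a polynomial ring over $\mathbb F$, supported in a single degree, its *top degree*. Its *algebra* is the quotient of the ring by $\{f:\int fg=0\text{ for all }g\}$. Starting from the identity functional on $\mathbb F$, we use two operations.

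* *Multiply by a homogeneous polynomial $g$.* Replace $\int f$ by $\int gf$.
* *Adjoin a variable $z$ with divisor $\sum m_y[y]$ and shift $h\in\mathbb Z$.* Here the $y$ are existing variables and $m_y\in\mathbb Z$. For $f$ not involving $z$, put
$$\int fz^k=\int f s_{k-h},\qquad \sum_k s_kt^k=\prod_y(1-yt)^{-m_y},$$
with $s_k=0$ for $k<0$.

These change the top degree by $-\deg g$ and by $h$. Relations that hold in the algebra continue to hold after either operation. The result depends only on the images of $g$ and of the $s_k$ in the algebra. Two operations commute if neither uses a variable created by the other.

Three cases of adjunction follow directly from the definition.

* **(G1)** If the series is $1$ and $h\ge0$, we tensor with $\mathbb F[z]/(z^{h+1})$. We call $z$ *free of order $h+1$*.
* **(G2)** If the series equals $(1-ut)^{-1}$ in the algebra, with $u$ linear, and $h=0$, then the algebra is unchanged and $z=u$.
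* **(G3)** If the divisor is $[y]-[x]$ and $h=-1$, the effect is to multiply by $y-x$ and set $z=y$.

A *diagram* is a sequence of pushes and pops on two stacks, numbered $0$ and $1$, which start and end empty. Each item $z$ carries an integer shift $h_z$. For items on different stacks, write $y\prec z$ if $y$ is popped while $z$ is present. Say that $z$ *sees* $y$ if, in addition, $y$ was pushed before $z$.

Fix $b\in\{1,2\}$. The form of a diagram is obtained by adjoining each item $z$ with shift $h_z$ and divisor $b\sum_{z\text{ sees }y}[y]$. One may use either the order of pushing or the order of popping. Define recursively
$$a_z=1+h_z+b\Big(\sum_{y\prec z}a_y-\#\{y:z\text{ sees }y\}\Big).\tag{1}$$
For $y\prec z$, put $E_{yz}=(z^{a_y}-y^{a_y})/(z-y)$ if $z$ sees $y$, and $E_{yz}=z^{a_y}$ otherwise. If all $a_z\ge1$, then
$$\int f=\text{the coefficient of }\prod_z z^{a_z-1}\text{ in }f\prod_{y\prec z}E_{yz}^{\,b}.\tag{2}$$
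This follows by induction in the order of popping, because modulo the $y^{a_y}$ the factors belonging to $z$ multiply to $z^{a_z-1-h_z}\sum_k s_kz^{-k}$. The same computation shows that the form vanishes at the first $z$ with $a_z\le0$. So all $a_z$ are positive whenever the form is nonzero over some field.

**Theorem D.** *Let $b=2$ if $e=2$, and $b=1$ if $e\ge3$. Take a diagram with $n$ items and all $a_z\ge1$, and put $a=\sum a_z$. In time polynomial in $e,n,a$, one can compute an $e$-regular partition $\lambda$ of some $r=O(en^2a^2)$, a word $\mathbf i$ and an integer $\kappa>0$ such that*
$$\dim1_{\mathbf i}D^\lambda=\kappa\cdot\dim_{\mathbb F}(\text{algebra of the diagram})$$
*for every $(\mathbb F,q)$ with this value of $e$.*

## 3. Proof of Theorem D

### 3.1. Standard facts

Let $R=\bigoplus R_\alpha$ be the quiver Hecke algebra of type $A^{(1)}_{e-1}$, with generators $1_{\mathbf i},x_k,\psi_k$. On strands of residues $i\ne j$ we have $\psi_k^2=\pm(x_k-x_{k+1})^{-(\alpha_i,\alpha_j)}$. Unless deformed by parameters, modules are finite-dimensional and the $x_k$ act nilpotently. A word $\mathbf i$ *occurs* in $M$ if $1_{\mathbf i}M\neq0$.

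* **(F1)** [KL] The formal character of the induced module $M\circ N$ is the shuffle product of the characters, or the quantum shuffle product in the graded setting. Characters of simple modules are linearly independent. Each simple module has a grading and a nondegenerate bilinear form of degree zero for which the generators are self-adjoint.
* **(F2)** [KL] Let $L$ be simple, and let $m=\varepsilon_i(L)$ be the largest number of final letters $i$ in a word occurring in $L$. Restriction to words ending in $i^m$ gives $L'\boxtimes L(i^m)$, with $L'$ simple and $L=\tilde f_i^mL'$.
* **(F3)** [BK, K, Br] $H_r$ is the level-one cyclotomic quotient of $R$ in rank $r$. The character of $S^\lambda$ is the sum of the residue words of its standard tableaux. On simple $H_r$-modules, $\tilde f_i$ adds the cogood $i$-box to the label. This rule depends only on $e$ and takes polynomial time.

### 3.2. Slots and weights

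Fix $T$. *Slot* $t\in\{0,\dots,T\}$ has residue $t\bmod e$. For $d\in\mathbb N^{T+1}$, let $\mathbf i(d)=0^{d_0}1^{d_1}\cdots T^{d_T}$, read modulo $e$. Write $\delta_t$ for the unit vectors.

Let $\psi_d$ be the product of the longest crossings in the blocks of this word, and put $M_d=\psi_d1_{\mathbf i(d)}M$. By the theory of the nil-Hecke algebra, $M_d$ is the image of an idempotent and is the joint kernel of the crossings inside blocks. Moreover
$$\dim1_{\mathbf i(d)}M=\dim M_d\cdot\prod_t d_t!.\tag{3}$$
We raise degrees in $M_d$ by $\sum\binom{d_t}2$. For a self-dual module, its graded dimension is then symmetric about zero.

Call $d$ a *weight* of $M$ if $M_d\ne0$, and call $M$ *visible* if it has a weight. The polynomial $\operatorname{ch}M=\sum_d(\dim M_d)c^d$ is additive in exact sequences and multiplicative under $\circ$. Order weights lexicographically, starting from slot $T$.

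We will use the following observation.

$(*)$ *If $\mathbf i$ occurs in a simple module $L$ and $\varepsilon_i(L)\ge m$, then some word obtained from $\mathbf i$ by moving $m$ letters $i$ to the end also occurs in $L$.*

Indeed, $L$ is generated by $1_{\mathbf i}L$. As a left module over the parabolic subalgebra separating the last $m$ strands, $R$ is generated by the crossings that move $m$ strands to the end and preserve the order of the others.

**Lemma 1.** *A simple module $L$ with largest weight $g$ equals $\tilde f_T^{g_T}\cdots\tilde f_0^{g_0}\mathbf 1$, where $\mathbf 1$ is the simple module of rank zero. Hence the polynomials $\operatorname{ch}L$ of visible simple modules are linearly independent.*

*Proof.* If $\varepsilon_T(L)>g_T$, then $(*)$ gives a larger weight. So $\varepsilon_T(L)=g_T$. The module $L'$ of (F2) has largest weight $(g_0,\dots,g_{T-1})$ on the remaining slots, and we induct. Distinct visible simple modules therefore have distinct leading monomials. ∎

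### 3.3. Moving a letter

For $0\le s\le T-e$, define the linear function
$$\nu_s(d)=d_{s+1}+d_{s+e-1}-d_s-d_{s+e}.$$
Let $\tau_s:M_{d+\delta_s}\to M_{d+\delta_{s+e}}$ be the product of crossings taking the last strand of block $s$ to the end of block $s+e$. Let $\sigma_s$, in the opposite direction, take the first strand of block $s+e$ to the start of block $s$. Both have degree $\nu_s(d)$.

If $*$ is the anti-involution fixing the generators, then
$$\tau_s\psi_{d+\delta_s}=\psi_{d+\delta_{s+e}}\sigma_s^*.$$
Both sides are reduced expressions for the same permutation. No three mutually crossing strands have residues $i,j,i$ with $i\ne j$, so the braid relations involved hold exactly.

This identity and its image under $*$ show that $\tau_s$ and $\sigma_s$ have the stated targets. For simple $L$, they also show that $\tau_s$ and $\sigma_s$ are adjoint for the nondegenerate forms $(\psi_dv,\psi_dv')=\langle v,\psi_dv'\rangle$ on the spaces $L_d$. The sum $p_t$ of the $x_k$ in block $t$ is self-adjoint.

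Let $\Delta=M^1\circ\dots\circ M^m$, with graded factors. A *splitting* of $d$ is an expression $d=\sum d^u$ with $d^u$ a weight of $M^u$. By (F1), $\Delta_d$ has the graded dimension of the sum over splittings of $\bigotimes M^u_{d^u}$, shifted by $\sum_{u<u'}\omega(d^u,d^{u'})$, where
$$\omega(d,d')=-\sum_{t>t'}(\alpha_t,\alpha_{t'})d_td'_{t'}-\sum_td_td'_t.$$
Moving a letter of $d^u$ from slot $s+e$ to slot $s$ changes this shift by
$$\sum_{u'<u}\nu_s(d^{u'})-\sum_{u'>u}\nu_s(d^{u'}).\tag{4}$$

Call a graded module *thin* if all its spaces $M_d$ have dimension at most one, and every $\sigma_s$ or $\tau_s$ between two nonzero ones is invertible.

Following [KKK], deform $M^u$ by adding an indeterminate $\theta_u$ of degree $2$ to each $x_k$. Let $\Delta[\theta]$ be the product of the deformed modules. Then $\Delta[\theta]_d$ is graded free over $\mathbb F[\theta]$ and specialises to $\Delta_d$ at $\theta=0$.

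**Lemma 2.** *Suppose the $M^u$ are thin. Over $\mathbb F(\theta)$, the space $\Delta[\theta]_d$ is a direct sum of lines indexed by splittings, on which $p_t$ acts as $\sum_ud^u_t\theta_u$. The maps $\sigma_s,\tau_s$ connect only splittings that differ by moving one letter of one $d^u$ between slots $s$ and $s+e$. For such a pair, the product of the two matrix entries is*
$$\gamma\prod_{u'\ne u}(\theta_u-\theta_{u'})^{\nu_s(d^{u'})},$$
*where $\gamma\in\mathbb F^\times$ depends only on $s,d,M^u,d^u$.*

*Proof.* Over $\mathbb F(\theta)$, the generalised eigenspaces of the $x_k$ are indexed by colourings of the strands by the factors $u$. The intertwiners of [KKK, Lemma 1.3.1] identify each of them with $\mathbb F(\theta)\otimes\bigotimes M^u$. Let $s_k$ exchange two adjacent differently coloured strands. Under these identifications, $\psi_k$ acts as follows.

* On strands of one colour $u$, it is the corresponding crossing of $M^u$.
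* On different colours and different residues, it is $s_k$ if the colours are increasing. Otherwise it is $s_k$ times the polynomial $\psi_k^2$.
* On different colours and equal residues, it is $\pm(x_k-x_{k+1})^{-1}(s_k-1)$, with a fixed sign.

A vector is therefore killed by the crossings inside blocks exactly when its components lie in the spaces $\bigotimes M^u_{d^u}$ and are unchanged by rearranging colours within blocks. This gives the lines. Symmetric polynomials of positive degree in an undeformed block act on $M^u_{d^u}$ as zero, for degree reasons. This gives the action of $p_t$.

Now apply $\tau_s$ to components in which the moving strand has colour $u$. The result is invariant within blocks, so we may read it off in a colouring where colour $u$ comes last in block $s+e$. To reach that colouring, the moving strand must take the term $s_k$ at every other-coloured strand of this block.

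We obtain the map $\tau_s$ of $M^u$, with a function of the moving strand's variable $x$ inserted. Up to sign, this function is
$$\prod_{u'<u}(x-\theta_{u'})^{d^{u'}_{s+1}+d^{u'}_{s+e-1}}\prod_{u'\ne u}(x-\theta_{u'})^{-d^{u'}_{s+e}}.$$
Positive powers of $x-\theta_u$ contribute zero, by thinness and degree. So we may put $x=\theta_u$.

The computation for $\sigma_s$ is the mirror image, with $u'>u$ in the first product and $d^{u'}_s$ in the second. The sign of the product of the two entries depends only on the numbers of other-coloured strands in the blocks. Multiplying gives the formula. ∎

### 3.4. Passing to the Hecke algebra

Let $\rho_K$ be the $e$-core with parts $(e-1)(K-k)$ for $1\le k\le K$. Rotate residues so that the top left position has residue $K-1$. Then all $K$ addable boxes have residue $0$.

Let $\beta$ be the content of $\rho_K$. Its block is a matrix algebra, with simple module $C=S^{\rho_K}$. If $\lambda\supseteq\rho_K$ has at most $K$ rows, the restriction of $S^\lambda$ to $R_\beta\otimes R_\alpha$ has the form $C\boxtimes S^{\lambda/\rho_K}$. We call $S^{\lambda/\rho_K}$ a *skew module with $K$ rows*. Its character counts standard skew tableaux.

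Repeatedly stripping all removable boxes of one residue from $\rho_K$ gives a word $\mathbf j$ for which $\dim1_{\mathbf j}C$ is an explicit product of factorials.

**Lemma 3.** *Let $L$ be a composition factor of a product of skew modules with $K$ rows in total. Suppose its largest weight $g$ has $g_0=K$. Then $D=\tilde f_T^{g_T}\cdots\tilde f_0^{g_0}C$ is a simple module for the Hecke algebra, and its restriction to $R_\beta\otimes R_\alpha$ is $C\boxtimes L$.*

*Proof.* Let $h_m$ be the word $0\,1\cdots(m-1)$ in the shuffle algebra, with $h_0=1$ and $h_m=0$ for $m<0$. For a partition $\mu$ with at most $K$ parts, the skew module of shape $(\rho_K+\mu)/\rho_K$ has character
$$\det(h_{\mu_j+e(k-j)})_{j,k\le K}.$$
This is the Jacobi–Trudi identity: its tail-swapping proof preserves residue words.

The determinant is $\prod h_{\mu_j}$ plus products whose indices have a larger sum of squares. So these characters span the same space as the products of $K$ elements $h_m$. The character of the given product of skew modules lies in that space. By (F1), $L$ is a composition factor of some $S^{\lambda/\rho_K}$. Hence $C\boxtimes L$ is a composition factor of the restriction of a simple Hecke module $D$.

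Let $\Lambda$ be the fundamental weight defining the Hecke algebra, and put $\varpi=\Lambda-\beta$. Every prefix of a word occurring in $D$ has the content $\beta'$ of a partition. The $e$-weight of that partition is nonnegative, and that of $\rho_K$ is zero. This says that
$$(\Lambda-\beta',\Lambda-\beta')\le(\Lambda,\Lambda)=(\varpi,\varpi).\tag{5}$$
So $\beta-\eta$ and $\beta+\eta$ cannot both be contents of prefixes if $\eta\neq0$. Otherwise (5) would give $(\eta,\eta)=(\varpi,\eta)=0$, whereas $\varpi$ pairs to $1$ with the null root.

A nontrivial minimal double coset crossing from content $(\beta,\alpha)$ to itself exchanges a suffix of the first part with a prefix of the second of the same content. All such crossings therefore act as zero on the restriction of $D$. Since $D$ is simple, its restriction is simple, and equals $C\boxtimes L$.

It remains to identify $D$. Let $i$ be the residue of $T$, and suppose $\varepsilon_i(D)>g_T$. Apply $(*)$ to the word $\mathbf j\,\mathbf i(g)$. No moved letter can come from $\mathbf j$:

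* If $i=0$, the remainder of $\mathbf j$ would violate (5), because $(\varpi,\alpha_0)=K>0$.
* If $i\ne0$, the remainder of $\mathbf j\,0^K$ would violate (5), because $\rho_K+(1^K)$ is a core with no removable $i$-box.

So $(*)$ produces a weight of $L$ larger than $g$, a contradiction. Thus $\varepsilon_i(D)=g_T$. Apply (F2) and induct on $T$. ∎

### 3.5. Interval modules

**Lemma 4.** *Let $e\le t^-<t^+\le T-e$ with $t^-\equiv t^+\pmod e$. There is a thin simple module $M$ with*
$$\operatorname{ch}M=c^f(c_{t^-}+c_{t^-+e}+\dots+c_{t^+}).$$
*Here $f$ is explicit and independent of $\mathbb F$. We have $\nu_s(f)=1$ for $s\in\{t^--e,t^+\}$, and $\nu_s(f)=0$ otherwise. The module $M$ is a composition factor of a product of two skew modules with $f_0\le2T/(e-1)$ rows in total, and $f_t\le f_0$ for all $t$.*

*Proof.* Given $s\le T-e$, let $m$ be maximal with $s+m(e-1)\le T$. Let $X_s$ be the skew module with $m$ rows whose row $k$ has length $s+1+k(e-1)$. Its outer shape is a rectangle. Its weights count fillings by slots of the correct residues, increasing along rows and columns.

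Number the boxes of each skew row from $0$. In the last row, box $j$ must receive slot $j$, since a delay by $e$ would overrun $T$. Box $j$ of any other row lies directly above box $j+e-1$ of the next row. By induction, it too must receive slot $j$.

So $X_s$ has a single weight $d$, of multiplicity one. Since $d_t-d_{t+1}$ counts the rows ending at slot $t$, we get $\nu_{s'}(d)=1$ for $s'=s$ and $0$ otherwise. Adding a box to the first row gives a skew module $\tilde X_s$ with
$$\operatorname{ch}\tilde X_s=c^d(c_{s+e}+c_{s+2e}+\cdots).$$

Let $X$ be the unique visible composition factor of $X_{t^--e}\circ X_{t^+}$, and let $f$ be its weight. Let $i$ be the residue of $t^\pm$. The weights of $X\circ L(i)$ are the $f+\delta_t$ with $t\equiv i$, each of multiplicity one.

By Lemma 2, specialised at $\theta=0$, the moves between consecutive weights are invertible except when $s\in\{t^--e,t^+\}$. So each of the three ranges
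$$t<t^-,\qquad t^-\le t\le t^+,\qquad t>t^+$$
lies in a single composition factor. By (4), the three ranges have different degrees. The one-dimensional weight spaces of a simple module all have the same degree, by self-duality. So the three factors are distinct.

Let $M$ and $M'$ be the second and third factors. Then $\operatorname{ch}(\tilde X_{t^--e}\circ X_{t^+})=\operatorname{ch}M+\operatorname{ch}M'$. By Lemma 1, $M$ is a composition factor of this product. ∎

### 3.6. The Gram matrix

Take the diagram of Theorem D and put $T=e(2n+2)$. If its $k$th operation is on stack $i\in\{0,1\}$, assign that operation slot $ek+i$. Each item $z$ then gives an interval $[t_z^-,t_z^+]$. Intervals from one stack are nested or disjoint, and all endpoints are distinct.

Let $M_z$ and $f^z$ be given by Lemma 4. Let $\Delta$ be the product of $a_z$ copies of each $M_z$, in the order of popping. In a splitting, each factor has a weight $f^z+\delta_t$, and we say that its *letter* is at $t$. Put
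$$g=\sum_za_z(f^z+\delta_{t_z^+}),\qquad d=g+\sum_z(\delta_{t^-_z}-\delta_{t_z^+}).$$
Then $g$ is the largest weight of $\Delta$, and $\Delta[\theta]_g$ is free on one generator $v$. Let $L$ be the composition factor of $\Delta$ with weight $g$. We compute $\dim L_d$.

Let $\sigma:\Delta[\theta]_g\to\Delta[\theta]_d$ process the items in the order of popping. For each $z$, it moves one letter from $t_z^+$ to $t_z^-$ using the maps $\sigma_s$. Let $\tau$ be the reverse composite of the maps $\tau_s$.

**Splittings.** Consider a splitting of the weight reached after any number of items have been processed. Every letter is at an endpoint of its own interval. Indeed, the $a_z$ letters at the endpoints of an outermost interval of a given residue can come only from its own factors. Remove these factors and induct.

So a splitting of $d$ is a choice of one copy $u_z$ of each $M_z$, whose letter is at $t^-_z$. All moves in $\sigma$ go left. Hence exactly one sequence of splittings leads to each choice, and in it only $u_z$ moves while $z$ is processed. The same holds for $\tau$. By Lemma 2, every component of $\sigma v$ is nonzero.

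**Exponents.** Let $\nu_z=\sum\nu_s$, summed over $s=t_z^-,t_z^-+e,\dots,t_z^+-e$. Then $\nu_z(f^z)=0$. While $z$ is processed, the value of $\nu_z$ on the weight of any other factor is as follows.

* For another copy of $M_z$, it is $-1$.
* For a copy of $M_y$, with $y\ne z$ on the same stack, it is $0$. If $y$ is nested inside $z$, then $f^y$ contributes $2$ and the letter contributes $-2$. Otherwise both contribute $0$.
* For a copy of $M_y$ on the other stack, it is $b$ if the letter lies inside the interval of $z$, and $0$ otherwise. The first case requires $y\prec z$. It then applies to all copies except $u_y$ if $z$ sees $y$, and to all copies otherwise.

**Generation.** The operator processing $z$ has degree $\sum_{u\ne u_z}\nu_z(d^u)$. By (4), the degree of the splitting changes by this amount plus $-2\sum_{u>u_z}\nu_z(d^u)$. By the list above, this correction is twice the number of copies of $M_z$ after $u_z$. Hence $\Delta[\theta]_d$ has a basis in the degrees
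$$\deg(\sigma v)+2\sum_z k_z,\qquad 0\le k_z<a_z.$$

Subtracting a linear form in $\theta$ from $p_{t_z^-}$ gives an operator $\xi_z$ whose eigenvalue on each line is $\theta_{u_z}$. The vectors $\prod\xi_z^{k_z}\sigma v$ have exactly the degrees just listed. By the Vandermonde determinant, they are linearly independent over $\mathbb F[\theta]$. Comparing Hilbert series shows that they form a basis.

Specialising, we get $\Delta_d=\mathbb F[\xi]\sigma v$. Therefore also $L_d=\mathbb F[\xi]\sigma v$.

**The form.** For a polynomial $F$, Lemma 2 and the list of exponents show that $\tau F(\xi)\sigma$ acts on $v$ as a fixed nonzero constant times
$$\sum_{(u_z)}F\big((\theta_{u_z})_z\big)\,\frac{\prod_{y\prec z}\prod_u(\theta_{u_z}-\theta_u)^b}{\prod_z\prod_{u\ne u_z}(\theta_{u_z}-\theta_u)}.$$
In the denominator, $u$ runs over copies of $M_z$. In the numerator, it runs over copies of $M_y$, omitting $u_y$ if $z$ sees $y$.

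Put $P_y(X)=\prod_u(X-\theta_u)$, over all copies of $M_y$. Each inner product in the numerator is the $b$th power of either $P_y(\xi_z)$ or $(P_y(\xi_z)-P_y(\xi_y))/(\xi_z-\xi_y)$. By Lagrange interpolation, the value of the sum at $\theta=0$ is the coefficient in (2), namely $\int F$.

By adjointness, the nondegenerate form on $L_d$ satisfies
$$(F\sigma v,G\sigma v)=\text{const}\cdot\int FG$$
with a nonzero constant. So $\dim L_d$ is the dimension of the algebra of the diagram.

Finally, apply Lemma 3 with $K=g_0=O(na)$. By (F3), it gives a label $\lambda$ that is independent of the field and computable in polynomial time. Its size is at most $eK^2+K(T+1)+a=O(en^2a^2)$. Take $\mathbf i=\mathbf j\,\mathbf i(d)$, with the rotation of residues undone, and $\kappa=\dim1_{\mathbf j}C\cdot\prod d_t!$. By (3), this proves Theorem D. ∎

## 4. Proof of Theorem C

Let $n_1,\dots,n_m\ge2$, and put $k=\sum(n_i-1)-1$. Take free variables $x_i$ of order $n_i$. Adjoin two further variables $z,z'$, each with divisor $2\sum[x_i]$, and with shifts $-1$ and $-k$.

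The top degree is zero. The number $\int1$ is the coefficient of $\prod x_i^{n_i-1}$ in $s_1s_k$, where $\sum s_jt^j=\prod(1-x_it)^{-2}$. Thus
$$\int1=2\Big(\prod_in_i\Big)\sum_i\Big(1-\frac1{n_i}\Big).\tag{6}$$
The algebra is $\mathbb F$ if this integer is nonzero in $\mathbb F$, and is zero otherwise.

This algebra comes from a diagram for either value of $b$.

* For $b=2$, push all the $x_i$ on one stack and $z,z'$ on the other. Pop the $x_i$, then pop $z',z$.
* For $b=1$, do the following for each $i$: push $x_i$ on stack $0$, push two items of shift $0$ on stack $1$, and pop $x_i$. By (G2), the two items equal $x_i$. Then push $z,z'$ on stack $0$, empty stack $1$, and pop $z',z$.

Given a large prime $\ell$, choose $Y=O(\log\ell)$ such that the product $\Pi$ of the primes $\pi\le Y$ is at least $\ell$. Then $\ell\nmid\Pi$. Let $B$ be the sum of these primes. Choose a multiple $N$ of $\ell$ with $B\le N/\Pi<B+1$.

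By the Chinese remainder theorem, there are integers $0\le c_\pi<\pi$ such that
$$j=N/\Pi-\sum_\pi c_\pi(1-1/\pi)$$
is an integer. It satisfies $0\le j\le B$. Let the list $(n_i)$ consist of $c_\pi$ copies of each $\pi$ and $2j$ further copies of $2$. Then $\sum(1-1/n_i)=N/\Pi$, so (6) is a positive multiple of $\ell$.

The diagram has $n=O(\log^2\ell)$ items, and $\sum n_i=O(\log^3\ell)$. By (1), $a=O(\log^5\ell)$. Theorem D gives $\lambda$ and $\mathbf i$, with $r=O(e\log^{14}\ell)$, such that $1_{\mathbf i}D^\lambda$ is nonzero over $\mathbb C$ and zero in characteristic $\ell$.

Specht characters depend only on $e$. Together with the decomposition matrix, they determine the simple characters. So the two decomposition matrices differ. ∎

## 5. Programming with diagrams in characteristic $p$

From now on $\operatorname{char}\mathbb F=p$. The numbers (1) can grow exponentially along chains for $\prec$, so we need diagrams in which these chains are short.

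Fix a constant $D$, and let $P$ be a power of $p$. A *program* is a sequence of *stages*. A stage has at most $D$ input variables and performs at most $D$ operations. Each operation is an adjunction with nonnegative shift, or a multiplication by $(y-x)^m$ for two variables $x,y$. At most $D$ of the stage's variables are *outputs*, and these are the inputs of the next stage. The first stage has no inputs. We require:

**(N)** If a stage is run alone, with inputs free of order $P$, then every output $u$ satisfies $u^P=0$.

All numerical parameters are written in unary.

**Proposition 5.** *From a program one can construct, in polynomial time, a diagram with the same algebra for $b=1$, in which the lengths of $\prec$-chains are bounded in terms of $D$.*

*Proof.* Let $Q\ge P$ be a power of $p$ larger than the sum of all positive shifts used below. That sum is polynomially bounded and does not depend on $Q$. By degree, every variable satisfies $y^Q=0$ throughout, so $(1-yt)^Q=1$.

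A *bundle of value $y$* is a run of $Q$ adjacent items on a stack, all equal to $y$ in the algebra. Seeing a whole bundle has no effect.

Call the stacks $A$ and $B$. Between the following procedures they consist of bundles. We read the bundles as a *row*, going up $A$ and then down $B$.

*Move with multiplicity $m$.* Pop $Q-1$ items of a top bundle, push $m$ items of shift $0$ on the other stack, and pop the last item. Each new item sees exactly one item of the bundle, so has the same value by (G2). With $m=0,Q,2Q$, this discards, transfers or duplicates a bundle.

*Adjoin.* Suppose the required variables are the top bundles of $B$. Move them to $A$, with multiplicities equal modulo $Q$ to their coefficients in the divisor. Push $z$ on $B$ with the required shift, and pop the moved items. Turn $z$ into a bundle by pushing $Q$ items of shift $0$ on $A$ and popping $z$.

*Multiply by $(y-x)^m$.* Proceed in the same way with divisor $[y]-[x]$, using $m$ items of shift $-1$ in place of $z$. Pop them without copying. This works by (G3).

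*Swap.* Suppose the top bundles of $B$ are $y$ and then $x$.

1. Move $y$ to $A$ with multiplicity $Q+1$, and $x$ with multiplicity $Q$.
2. Push $Q$ items of shift $0$ on $B$, then pop $Q-1$ items of value $x$.
3. Push $z$ on $B$ with shift $1$, then pop the last $x$ and one $y$.
4. Turn $z$ into two bundles on $A$.

The items pushed in step 2 have divisor $Q[x]+[y]$, so form a bundle of value $y$. The divisor of $z$ is $[x]+[y]$. This part of the row now reads $y,z,z,y$. Use its first two bundles to multiply by $z-y$.

If $\sum s_kt^k=(1-xt)^{-1}(1-yt)^{-1}$, then integrating out $z$ sends $z^k(z-y)$ to $s_k-ys_{k-1}=x^k$. So the algebra is as it was before the swap, $z=x$, and the row reads $x,y$.

Apart from the incidences specified, every item sees each bundle entirely or not at all. Temporary items are pushed and popped within one procedure, so they are seen only as specified. Adjoining items in the order of pushing therefore justifies all four procedures.

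**Running the stages.** Run each stage separately on new inputs, free of order $P$, without touching earlier bundles. This takes a bounded number of procedures per stage. End the stage by leaving on $A$ its inputs in reverse order, followed by its outputs. At each boundary between stages, the row then reads
$$u_1,\dots,u_j\mid v_j,\dots,v_1,$$
where $v_i$ is to be identified with $u_i$.

Multiplication by $(v_i-u_i)^{P-1}$ makes this identification. Indeed, when $u^P=0$, the coefficient of $v^{P-1}$ in $v^k(v-u)^{P-1}$ is $u^k$ for every $k\ge0$. So adjoining $v$ freely and multiplying by this polynomial is the same as setting $v=u$. Since independent operations commute, it remains to perform these multiplications.

**Joining the stages.** We use at most $D$ rounds. Each treats the innermost remaining pair at every boundary, and consists of two passes.

The first pass moves the whole row to $B$. Ordinary bundles have multiplicity $Q$. For each chosen pair, the member $x$ that ends up higher on $B$ has multiplicity $Q-1$, and the other member $y$ has multiplicity $1$.

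The second pass moves everything back. At a chosen pair, it pushes $P-1$ items of shift $-1$, pops the items $x$, pushes $Q-P+1$ items of shift $0$, and pops $y$.

The items pushed in the second pass do not see one another, so we may adjoin them in reverse order of pushing. Suppose the pairs reached later have been identified. Their divisors $(Q-1)[x]+[y]$ then have no effect. By (G3), the current pair contributes the factor $(y-x)^{P-1}$. This forces $x=y$, since $(y-x)^P=0$ by (N), and the induction continues. The $Q$ new items form a bundle, which we discard in the next pass. After the last round, empty the stack.

**Depth.** Consider an item pushed and popped within one stage. All its $\prec$-predecessors are also pushed and popped within that stage. A stage has boundedly many runs of pops on a single stack, and a $\prec$-chain alternates between stacks. So these chains have bounded length.

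An item left on $A$ by a stage has only predecessors of the kind just considered. An item pushed in a pass has only predecessors popped in that pass. There are at most $2D$ passes, so all chains have bounded length. ∎

**Corollary 6.** *Fix $e\ge3$ and $p$, or fix $e=p=2$. From a program with nonzero algebra $\mathcal A$, one can compute in polynomial time $\lambda,\mathbf i$ and $\kappa>0$ with $\dim1_{\mathbf i}D^\lambda=\kappa\dim\mathcal A$.*

*Proof.* Bounded depth makes the numbers (1) polynomially bounded. For $e\ge3$, apply Theorem D.

For $e=p=2$, use the same diagram with $b=2$ and shifts $2h_z+1$, and call its form $\int'$. We have $(1-yt)^{-2}=(1-y^2t^2)^{-1}$. By induction on the items, for $\epsilon_z\in\{0,1\}$,
$$\int' F\big((z^2)_z\big)\prod_z z^{\epsilon_z}=\begin{cases}\int F&\text{if all }\epsilon_z=1,\\0&\text{otherwise.}\end{cases}$$
If there are $n$ items, the new algebra therefore has dimension $2^n\dim\mathcal A$. Apply Theorem D again. ∎

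## 6. Proofs of Theorems A and B

### 6.1. Sums of ideals

Let $M\ge p$ be a power of $p$. For $F\in\mathbb F[w_0,\dots,w_m]$, let $F_i(t)$ be its specialisation at $w_i=t$, with all other variables zero. A *bouquet of degree $M$* is a form
$$\int F=\sum_i\epsilon_i\,[t^M]F_i(t),\qquad\epsilon_i\in\mathbb F^\times.$$
In its algebra the $w_i$ are linearly independent, and $w_iw_j=0$ for $i\ne j$. By (G2), a sum of distinct $w_i$ can be adjoined as a new variable without changing the algebra.

Bouquets can be built one branch at a time. Suppose $u$ is linear and $\int u^M=\eta\ne0$. Adjoin $w'$ free of order $M+1$, and multiply by $(u-w')^M=u^M-w'^M$. The result is the bouquet with coefficients
$$(-\epsilon_0,\dots,-\epsilon_m,\eta).\tag{7}$$

**Lemma 7.** *Let $N$ be the algebra of a form of top degree $s$. Let $g_0,\dots,g_m$ be products of linear forms, generating an ideal $I$ of $N$. Put $k_i=\sum_{j\ne i}\deg g_j$, and suppose $M>s+\max k_i$. Tensor with a bouquet of degree $M$, put $v_i=\sum_{j\ne i}w_j$, and multiply by*
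$$E=\prod_i\ \prod_{x\text{ a linear factor of }g_i}(x-v_i).$$
*The resulting algebra has dimension*
$$2\dim I+\sum_i(M-k_i-1)\dim(g_iN).$$

*Proof.* The form factors through the ring of tuples $(F_i)\in\prod_iN[t]$ with a common constant term. The $i$th component of $E$ is $g_if_i$, where $\pm f_i$ is homogeneous and monic in $t$ of degree $k_i$. A tuple lies in the radical exactly when
$$g_if_iF_i\equiv0\pmod{t^M}\ \text{ for all }i,\qquad\sum_i\epsilon_i[t^M](g_if_iF_i)=0.$$

Since $N$ vanishes above degree $s$ and $M>s+k_i$, the quotient $t^M/f_i$ is a polynomial with zero constant term. Up to sign, it is monic of degree $M-k_i$. Divide by it:
$$F_i=(t^M/f_i)A_i+B_i,\qquad\deg B_i<M-k_i.$$
The $A_i$ are arbitrary, and the $B_i$ are constrained only to share their constant term. The conditions become $g_iB_i=0$ for all $i$, and $\sum\epsilon_ig_iA_i(0)=0$.

The common constant term must lie in $\operatorname{Ann}I=I^\perp$, which has codimension $\dim I$. Each of the other $M-k_i-1$ coefficients of $B_i$ contributes codimension $\dim g_iN$. The condition on the $A_i(0)$ contributes $\dim I$. ∎

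### 6.2. Encoding a machine

Fix a deterministic one-tape machine deciding a PSPACE-complete problem. By padding the input, we may assume that on an input of length $n$ it stays within those $n$ cells. We may also assume that it moves its head at every step, and halts in an accepting or a rejecting state.

Use a fixed alphabet $\Sigma$ with three types of letters:

* type $L$: a tape symbol to the left of the head;
* type $H$: the symbol under the head, together with the state;
* type $R$: a tape symbol to the right of the head.

The legal adjacent pairs have types $LL,LH,HR,RR$. A transition replaces a pair $(\alpha,\beta)$ by $(\alpha',\beta')$, with types $HR\to LH$ or $LH\to HR$. In both cases the mixed pairs $(\alpha,\beta')$ and $(\alpha',\beta)$ are illegal. A transition preserves the legality of a word in both directions.

For $1\le k\le n$, let $N_k$ be the algebra of a bouquet of degree $p$ on variables $y_{k,\alpha}$, $\alpha\in\Sigma$. Put $N=\bigotimes N_k$. Let $J\subseteq N$ be generated by:

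1. $y_{k-1,\alpha}\,y_{k,\beta}$, for each illegal pair;
2. $(y_{k-1,\alpha}+y_{k-1,\alpha'})(y_{k,\beta}+y_{k,\beta'})$, for each transition;
3. $y_{k,\alpha}$, for each letter with an accepting state.

For $c\in\Sigma^n$, put $y_c=\prod_ky_{k,c_k}$.

**Lemma 8.** *If $c$ is an initial configuration, then $y_c\in J$ if and only if the machine accepts.*

*Proof.* The $y_c$ form a basis of the part of $N$ of multidegree $(1,\dots,1)$. In this multidegree, $J$ is spanned by the illegal words, the words with an accepting letter, and the sums $y_c+y_{c'}$ for transitions $c\to c'$ between configurations. If the machine accepts, an alternating sum shows that $y_c\in J$.

Conversely, define a functional by $y_c\mapsto(-1)^j$ if $c$ is a configuration that rejects after exactly $j$ steps within the $n$ cells, and $y_c\mapsto0$ otherwise. It vanishes on this part of $J$. So an initial configuration that rejects does not lie in $J$. ∎

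### 6.3. Hardness

List the generators of $J$ as $g_1,\dots,g_m$. Assign each to the last cell it involves. By repeating generators, arrange that each cell receives an even number. Given a word $c\in\Sigma^n$, put $g_0=y_c$. Let $M$ be the least power of $p$ exceeding $np+\sum\deg g_i$, and put $P=pM$.

We build the algebra of Lemma 7 by a program. Stage $0$ creates $w$ free of order $P$ and $w_0$ free of order $M+1$. It outputs $w$, $w_0$ and $u=w_0$.

Stage $k$, for $1\le k\le n$, receives $w,w_0,u$ and the variables of cell $k-1$, if any. It does the following.

1. Build $N_k$ using (7), attaching each branch to the previous branch variable.
2. For each pair of generators $g_i,g_{i+1}$ assigned to cell $k$, adjoin $w_i,w_{i+1}$ free of order $M+1$. Multiply by $(u-w_i)^M(w_i-w_{i+1})^M$. Replace $u$ by a new variable with divisor $[u]+[w_i]+[w_{i+1}]$ and shift $0$.
3. For these generators and for $i=0$, adjoin $v_i$ with divisor $[w]-[w_i]$ and shift $0$. Adjoin the sums of two cell variables that occur as factors of these generators.
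4. Multiply by $x-v_i$ for each linear factor $x$ of each assigned $g_i$. Also multiply by $y_{k,c_k}-v_0$.

It outputs $w,w_0$, the current $u$, and the variables of cell $k$. A final stage multiplies by $(w-u)^{P-1}$.

The stages have bounded size. Condition (N) is clear for all outputs except $u$. For $u$, perform step 2 first, on a free input of order $P$. The resulting form has top degree $P-1$, so $u^P=0$.

To identify the algebra, reorder the operations so that all steps 1 and 2 come first. By (7), each pair in step 2 adds two branches with coefficients $-1,1$ and keeps the old coefficients. Inductively, $u=\sum w_i$ and $\int u^M=1$. Next create $w$ and perform the final multiplication, which sets $w=u$. Since $w_i(w-w_i)=0$, (G2) gives $v_i=w-w_i$. Steps 4 then multiply by exactly $E$.

We have $\dim(y_cN)=p^n$ for every $c$. By Lemma 7, the program's algebra is therefore nonzero, of dimension
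$$2\dim(J+y_cN)+\text{a constant independent of }c.$$

Apply Corollary 6 twice: once with $c$ the initial configuration, and once with a word containing an accepting letter. By Lemma 8, the two algebras have equal dimension exactly when the machine accepts. We have thus computed, in polynomial time, data such that
$$\text{the machine accepts}\iff\kappa'\dim1_{\mathbf i}D^\lambda=\kappa\dim1_{\mathbf i'}D^{\lambda'}.\tag{8}$$
This proves the hardness assertions of Theorem A. For symmetric groups $e=p$, so Corollary 6 covers every prime.

### 6.4. The upper bound

Let $L_k$ be the Jucys–Murphy elements of $\mathbb F_pS_r$, and let $p^j$ be the least power of $p$ with $p^j\ge r!$. Then
$$1_{\mathbf i}=\prod_k\big(1-(L_k-i_k)^{(p-1)p^j}\big).$$
The number $\dim1_{\mathbf i}D^\lambda$ is the rank of the matrix $\langle1_{\mathbf i}e_{\mathsf s},e_{\mathsf t}\rangle$. Here $e_{\mathsf s},e_{\mathsf t}$ run over the standard polytabloids in the permutation module of shape $\lambda$.

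The matrices of the $L_k$ and of the polytabloids have size at most $r!$, and their entries are computable in polynomial time. Matrix products, powers and ranks over $\mathbb F_p$ are computable in space polylogarithmic in the matrix size [Mu]. That space is polynomial in $r$. This completes the proof of Theorem A. ∎

### 6.5. Proof of Theorem B

Let $\mathsf D$ be the square part of the decomposition matrix indexed by $p$-regular partitions. It is unitriangular for the dominance order, and
$$\dim1_{\mathbf i}D^\lambda=\sum_\mu(\mathsf D^{-1})_{\lambda\mu}\dim1_{\mathbf i}S^\mu,\qquad\mathsf D^{-1}=\sum_{k\le r^2}(1-\mathsf D)^k.$$
The second sum stops at $r^2$ because $\sum\mu_j^2$ is strictly monotone along a dominance chain. The numbers $\dim1_{\mathbf i}S^\mu$ count tableaux, so lie in #P.

GapP is closed under exponentially long sums and polynomially long products [FFK]. If decomposition numbers lie in GapP, then (8) expresses a PSPACE-complete problem as the vanishing of a GapP function. Hence
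$$\mathrm{PSPACE}\subseteq\mathrm{C_=P}\subseteq\mathrm{PP}\subseteq\mathrm{PSPACE}.$$

The same argument shows unconditionally that PSPACE is contained in PP with an oracle for decomposition numbers. This gives the assertion about the counting hierarchy.

Finally, let $\mathsf W$ be the unitriangular matrix of dominant weight multiplicities of the simple polynomial $GL_r$-modules of degree $r$, and let $\mathsf K$ be the Kostka matrix. Then $\mathsf K\mathsf W^{-1}$ is the decomposition matrix of the Schur algebra, which contains that of $S_r$ [Ma]. Inverting $\mathsf W$ as above reduces the last assertion to the first two. ∎
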